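\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pl}{(-\Delta_p)^s}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ls}{L^{p-1}_{sp}(\R^N)}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{\large\bf Dahlberg's theorem for the fractional $p$-Laplacian in Lipschitz domains, with applications to boundary traces and an almost everywhere Hopf lemma}
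\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^N$ be a Lipschitz domain and let $d$ be the distance to its boundary. We consider nontrivial nonnegative fractional $p$-harmonic functions that vanish outside $\Omega$ near a boundary point. We prove that $u/d^s$ has a finite and positive nontangential limit almost everywhere, and that this limit satisfies a scale-invariant reverse H\"older inequality with an exponent $q>p$. This is the nonlinear nonlocal counterpart of the theorems of Dahlberg and of Lewis and Nystr\"om.

For the Dirichlet problem $(-\Delta_p)^su=f$ with $f$ bounded and of arbitrary sign, we deduce that $u/d^s$ has nontangential limits almost everywhere and a nontangential maximal function in $L^q(\partial\Omega)$. In an arbitrary open set, we obtain Hopf's lemma with the exponent $s$ at $\mathcal H^{N-1}$-almost every conical boundary point. The results hold for all $N\ge2$, $0<s<1$ and $1<p<\infty$, with no restriction on the Lipschitz constant.
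\end{abstract}

\section{Introduction}

In nonlocal Dirichlet problems the quotient $u/d^s$ takes the place of the normal derivative. In a smooth domain it is continuous up to the boundary, and positive there if $u$ is a positive supersolution. In a Lipschitz domain it can vanish or blow up at corners, and corners can be dense. For the Laplacian, Dahlberg's theorem \cite{Dahlberg} shows that this behaviour is exceptional: the normal derivative of the Green function is finite and positive almost everywhere and satisfies a reverse H\"older inequality. Lewis and Nystr\"om \cite{LN07,LN08} extended the theorem to the $p$-Laplacian, and Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR} recently obtained a version for the fractional Laplacian. We prove it for the fractional $p$-Laplacian.

Let $N\ge2$, $0<s<1$ and $1<p<\infty$, and write
\[
\pl u(x)=\mathrm{P.V.}\int_{\R^N}\frac{\Psi_p(u(x)-u(y))}{|x-y|^{N+sp}}\,dy,\qquad \Psi_p(t):=|t|^{p-2}t .
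\]
Let $\Omega$ be a bounded Lipschitz domain, $d(x):=\dist(x,\partial\Omega)$, and let $\sigma$ be the surface measure of $\partial\Omega$. For a ball $B$ centred on $\partial\Omega$ we study weak solutions of
\begin{equation}\label{mp}
\pl u=f\ \text{ in }\Omega\cap B,\qquad u=0\ \text{ in }B\setminus\Omega .
\end{equation}
For $\xi\in\partial\Omega$ and an aperture $A$, which is large in terms of the Lipschitz character of $\Omega$, set
\[
\Gamma_r(\xi):=\{x\in\Omega\cap B_r(\xi):|x-\xi|<A\,d(x)\},\qquad
\cN^+_ru(\xi):=\sup_{\Gamma_r(\xi)}\frac{|u|}{d^s},\qquad
\cN^-_ru(\xi):=\inf_{\Gamma_r(\xi)}\frac{|u|}{d^s}.
\]
If $u/d^s$ has a limit at $\xi$ within $\Gamma_r(\xi)$ for every aperture, we denote it by $\partial^su(\xi)$. Below, $r_\Omega$ is a small radius determined by the Lipschitz character.

Our main result concerns nonnegative solutions.

\begin{theorem}\label{mt}
There are $q>p$, $\tau>0$ and $C$, depending only on $N,s,p,A$ and the Lipschitz character of $\Omega$, with the following property. Let $\xi_0\in\partial\Omega$, $0<r\le r_\Omega$ and $\Sigma:=\partial\Omega\cap B_r(\xi_0)$. Let $u\ge0$ in $\R^N$, $u\not\equiv0$, solve \eqref{mp} in $B=B_{4r}(\xi_0)$, where $f\ge0$ is a constant.
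\begin{itemize}
\item[(a)] If $x_r\in\Gamma_r(\xi_0)$ and $|x_r-\xi_0|=r/2$, then
\[
\frac1C\Big(\fint_\Sigma(\cN^+_ru)^q\,d\sigma\Big)^{1/q}\le\frac{u(x_r)}{r^s}\le C\Big(\fint_\Sigma(\cN^-_ru)^{-\tau}\,d\sigma\Big)^{-1/\tau}.
\]
\item[(b)] The limit $\partial^su$ exists and lies in $(0,\infty)$ at $\sigma$-almost every point of $\Sigma$, and
\[
\Big(\fint_\Sigma(\partial^su)^q\,d\sigma\Big)^{1/q}\le C\fint_\Sigma\partial^su\,d\sigma .
\]
\end{itemize}
\end{theorem}

The case $f=0$ is that of fractional $p$-harmonic functions, and $f=1$ includes the torsion function.

The main obstacle is the lack of a second conserved quantity. For the $p$-Laplacian there are two natural measures on the boundary: the flux $|\nabla u|^{p-1}d\sigma$, and the measure $|\nabla u|^pd\sigma$ given by the Rellich identity. Comparing their sizes gives the reverse H\"older inequality \cite{JK,LN07}. For a nonlocal operator the flux is spread over the whole complement of $\Omega$. Only the second measure remains on the boundary, and its size does not prevent it from being singular. When $p\neq2$ there is no Green function or Poisson kernel to fall back on. Moreover, the linearized kernel is degenerate or singular wherever the increments of $u$ vanish.

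The first application is to the Dirichlet problem. Here $f$ is only measurable and $u$ may change sign.

\begin{theorem}\label{thm:dir}
Let $f\in L^\infty(\Omega)$, and let $u\in W^{s,p}(\R^N)$ solve $\pl u=f$ in $\Omega$ with $u=0$ in $\R^N\setminus\Omega$. Let $q>p$ be as in Theorem~\ref{mt}.
\begin{itemize}
\item[(a)] $\|\cN^+_{r_\Omega}u\|_{L^q(\partial\Omega)}\le C\|f\|_\infty^{1/(p-1)}$, with $C=C(N,s,p,A,\Omega)$. Moreover, $u/d^s\in L^{\bar q}(\Omega)$ for some $\bar q>p+\frac1s$.
\item[(b)] The limit $\partial^su$ exists $\sigma$-almost everywhere on $\partial\Omega$.
\end{itemize}
\end{theorem}

The second application needs no regularity of the domain.

\begin{theorem}\label{thm:hopf}
Let $\Omega\subset\R^N$ be any open set. Let $u\ge0$ in $\R^N$ be continuous and positive in $\Omega$ and satisfy $\pl u\ge0$ weakly in $\Omega$. There is a set $Z\subset\partial\Omega$ with $\mathcal H^{N-1}(Z)=0$ such that the following holds. If $\xi\in\partial\Omega\setminus Z$ and $\xi+(\mathcal C\cap B_\rho)\subset\Omega$ for an open cone $\mathcal C$ and some $\rho>0$, then
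\[
\liminf_{x\to0,\ x\in\mathcal C'}\frac{u(\xi+x)}{|x|^s}>0\qquad\text{for every closed cone }\mathcal C'\subset\mathcal C\cup\{0\}.
\]
\end{theorem}

At a prescribed vertex, Biswas and Quaas \cite[Theorem~1.3]{BQ} found the optimal exponent in such a lower bound. It depends on the cone, and it is at least $s$ for cones contained in a half-space. Theorem~\ref{thm:hopf} shows that the half-space exponent is valid at almost every vertex, however narrow the cone.

\medskip
\noindent\textbf{Novelty and related work.} As far as we know, for $p\ne2$ neither the almost everywhere positivity of $\partial^su$ nor a reverse H\"older inequality has appeared for Lipschitz domains, even with small constant. In $C^{1,1}$ domains, $u/d^s$ is bounded \cite{IMS16} and H\"older continuous \cite{IMS20,IM}, and Hopf's lemma holds under an interior ball condition \cite{DPQ}. In Lipschitz domains one has Besov estimates \cite{BLN} and the pointwise bounds of \cite{BQ}, whose exponents are dictated by interior and exterior cones. Nystr\"om \cite{Nys} proved a boundary Harnack inequality in sufficiently flat Reifenberg domains for $2\le p<2/(1-s)$. That result compares two solutions with each other, and not with $d^s$. For $p=2$, reverse H\"older inequalities for the $s$-harmonic measure of a Lipschitz domain are due to \cite{CFR}.

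Our proof uses no boundary Harnack principle, no linearization and no differentiability of $u$. The first domain variation of the energy defines a positive measure $\mu$ on the boundary, whose averages are comparable to $(u/d^s)^p$. Such variations underlie the Pohozaev identities in smooth domains of \cite{RS,DFW} and, for general $p$, of Ortega \cite{Ortega}, who also writes the variation as a convexity remainder. The central step is to show that $\mu$ has a density in $L\log L$ when the slope of the boundary is nearly constant. We slide the solution along the boundary by bi-Lipschitz maps that preserve the domain. Monotonicity of the operator bounds the resulting change of $\mu$ in terms of the distortion of these maps, and the squared distortions sum to a Carleson measure. This bounds the entropy of $\mu$. An induction on the range of the slope then gives the general case.

Several classical ideas enter. Localized translations go back to Savar\'e \cite{Savare}, and were used for the present operator in \cite{BLN}. The flattening map is that of Dahlberg, Kenig and Stein \cite{DKS}. The link between $A_\infty$ and square sums of the relative oscillations of a measure comes from \cite{FKP}. The induction combines David's rising sun argument \cite{David} with comparison in subdomains, as in \cite{DJ}.

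The paper is arranged as follows. Section~\ref{sec:prel} collects the tools, and Section~\ref{sec:mu} introduces $\mu$. Section~\ref{sec:small} treats nearly constant slopes. Section~\ref{sec:gen} treats general graphs and proves Theorem~\ref{mt}(a). The remaining assertions are proved in Section~\ref{sec:lim}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and weak solutions}

We write $x=(x',x_N)$ and $\HH:=\{x_N>0\}$. Balls in $\R^N$ and $\R^{N-1}$ are denoted by $B_r(x)$ and $\Delta_r(x')$, with the centre omitted when it is $0$, and $B^+:=B\cap\HH$. The centred maximal operator in either space is $M$. For a function $\theta$ on $\R^{N-1}$ we set $\theta_r:=r^{1-N}\theta(\cdot/r)$. We abbreviate
\[
\delta u:=u(x)-u(y),\qquad K(x,y):=|x-y|^{-N-sp},\qquad [u]_D^p:=\iint_{D\times D}|\delta u|^pK .
\]
For a bi-Lipschitz map $F$ of $\R^N$ with Jacobian $J_F$, let $K_F(x,y):=J_F(x)J_F(y)K(Fx,Fy)$. Set
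\[
T(u;x,r):=\Big(r^{sp}\int_{\R^N}\frac{|u(y)|^{p-1}}{(r+|y-x|)^{N+sp}}\,dy\Big)^{\frac1{p-1}},
\]
and let $\Ls$ be the space where this quantity is finite. It changes by a bounded factor when $x$ moves by $O(r)$ or $r$ changes by a bounded factor, and
\begin{equation}\label{eq:T}
T(u;x,\ell)\le(\ell/r)^{\frac{sp}{p-1}}\,T(u;x,r)\qquad\text{for }\ell\ge r .
\end{equation}

A function $u\in W^{s,p}_{\rm loc}(D)\cap\Ls$ is a weak solution of $\pl u=f$ in $D$ if $\frac12\iint\Psi_p(\delta u)\,\delta\phi\,K=\int f\phi$ for all $\phi\in C_c^\infty(D)$. Sub- and supersolutions are defined as usual. In \eqref{mp} we also require $u\in W^{s,p}_{\rm loc}(B)$. By translation and mollification, \eqref{mp} may then be tested with any $\phi\in W^{s,p}(\R^N)$ that vanishes outside $\Omega$ and has compact support in $B$.

The letter $\varphi$ denotes a Lipschitz function on $\R^{N-1}$ with $\nabla\varphi\in[-L,L]^{N-1}$ almost everywhere. We put $\Omega_\varphi:=\{x_N>\varphi(x')\}$ and $\bar x:=(x',\varphi(x'))$. Unless stated otherwise, constants depend only on $N,s,p,L$, and $a\approx b$ means $C^{-1}b\le a\le Cb$.

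\begin{definition}
We write $u\in\cP(\varphi,B)$ if $u\ge0$ in $\R^N$, $u\not\equiv0$, and $u$ solves \eqref{mp} with $\Omega=\Omega_\varphi$ and a constant $f\ge0$. For such $u$ we set
\[
\kappa(x',t)=\kappa_u(x',t):=t^{-s}u(\bar x+te_N),\qquad t>0 .
\]
\end{definition}

\subsection{The toolbox: comparison, local estimates and weights}

We rely on the following known results. They hold for all $N,s,p$; when $sp\ge N$ one uses a Sobolev inequality of lower order, as explained in \cite[Section~2.2]{BQ}.

\begin{itemize}
\item[\textbf{(K1)}] \textbf{Dirichlet problem and comparison} \cite{dkp,IMS16}. Let $D$ be a bounded Lipschitz domain. For $f\in L^\infty(D)$ and $\psi\in C_c^\infty(\R^N)$ there is a unique solution $u\in W^{s,p}(\R^N)$ of $\pl u=f$ in $D$ with $u=\psi$ outside $D$, and it is bounded. Let $u_1,u_2\in\Ls$ be of class $W^{s,p}$ near $\overline D$. If $\pl u_1\le\pl u_2$ in $D$ and $u_1\le u_2$ outside $D$, then $u_1\le u_2$.

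\item[\textbf{(K2)}] \textbf{Local estimates} \cite{dkp,BP,Cozzi,KKP}. Let $u$ solve \eqref{mp} with $f$ bounded, let $B_{4r}(x)\subset B$, and put $T_*:=T(u;x,r)+(r^{sp}\|f\|_\infty)^{1/(p-1)}$. Then
\[
\sup_{B_{2r}(x)}|u|\le CT_*,\qquad [u]^p_{B_r(x)}\le Cr^{N-sp}T_*^p .
\]
If also $B_{4r}(x)\subset\Omega$, then $r^{\alpha_0}[u]_{C^{\alpha_0}(B_r(x))}\le CT_*$ for some $\alpha_0>0$. The proof of the first bound uses only the test functions $(\pm u-k)_+\zeta^p$ with $k\ge0$, which are admissible across $\partial\Omega$. The usual interpolation and covering argument lowers the $L^p$ average in it to an $L^{p-1}$ average. The second bound is Caccioppoli's inequality.

\item[\textbf{(K3)}] \textbf{Harnack inequality with tail} \cite{dkp2,Cozzi}. If $u\ge0$ in $\R^N$ and $\pl u=f$ in $B_{2r}(x)$ with a constant $f\ge0$, then
\[
T(u;x,r)+(r^{sp}f)^{\frac1{p-1}}\le C\inf_{B_r(x)}u .
\]
The term with $f$ is bounded by comparison with the torsion function of a ball. The rest is Harnack's inequality together with the tail estimate \cite[Lemma~4.2]{dkp2}.

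\item[\textbf{(K4)}] \textbf{Half-line profile and Hopf's lemma.} By \cite[Lemma~3.1]{IMS16}, locally uniformly in $t>0$,
\begin{equation}\label{eq:line}
\lim_{\epsilon\to0}\int_{|\rho|>\epsilon}\frac{\Psi_p(t^s-(t+\rho)_+^s)}{|\rho|^{1+sp}}\,d\rho=0,
\end{equation}
so that $w_0(x):=(x_N)_+^s$ solves $\pl w_0=0$ in $\HH$. If $u\ge0$ in $\R^N$ is of class $W^{s,p}$ near $\overline{B_r(z)}$ and $\pl u\ge0$ in $B_r(z)$, then
\[
u(x)\ge c\,(1-|x-z|/r)^s\inf_{B_{r/2}(z)}u\qquad\text{in }B_r(z).
\]
This follows from \cite[Theorem~1.5]{DPQ} by comparison with a fixed solution in an annulus; see also \cite[Section~2.2]{BQ}.

\item[\textbf{(K5)}] \textbf{Real-variable inequalities} \cite{Hajlasz,Stein}. A Lipschitz map $E$ satisfies
\[
|E(x)-E(y)|\le C|x-y|\big(M|DE|(x)+M|DE|(y)\big).
\]
For $g\ge0$ one has $\int_{\Delta_1}Mg\le C+C\int g\log(1+g)$. If a measure $\lambda$ on $\HH$ satisfies $\lambda(B^+_\rho(x',0))\le\lambda_0\rho^{N-1}$ for all $x',\rho$, then Carleson's embedding gives
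\[
\int_\HH g\,d\lambda\le C\lambda_0\int_{\R^{N-1}}\sup_{|x'-y'|<x_N}g(x)\,dy' .
\]

\item[\textbf{(K6)}] \textbf{$A_\infty$ weights} \cite{CF}. Let $\mu\neq0$ be a finite doubling measure on a cube $Q_0$. Suppose that for some $\theta>0$, all cubes $Q\subset Q_0$ and all Borel sets $E\subset Q$ with $|E|\le\theta|Q|$, we have $\mu(E)\le(1-\theta)\mu(Q)$. Then $\mu=k\,dx'$, and for some $\beta>0$
\begin{equation}\label{eq:Ainf}
\frac1C\Big(\fint_{Q_0}k^{1+\beta}\Big)^{\frac1{1+\beta}}\le\fint_{Q_0}k\le C\Big(\fint_{Q_0}k^{-\beta}\Big)^{-\frac1\beta}.
\end{equation}
Here $\beta$ and $C$ depend only on $N$, $\theta$ and the doubling constant.
\end{itemize}

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:basic}
Let $u\in\cP(\varphi,B)$, $x\in\overline{\Omega_\varphi}$, $B_{4r}(x)\subset B$ and $T:=T(u;x,r)$. Then
\[
\sup_{B_{2r}(x)}u\le CT,\qquad[u]^p_{B_r(x)}\le Cr^{N-sp}T^p,\qquad r^{sp}f\le CT^{p-1},\qquad u(x+re_N)\approx T .
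\]
\end{lemma}

\begin{proof}
Apply (K3) in a ball $B_{cr}(x+re_N)\subset\Omega_\varphi\cap B$, and then (K2).
\end{proof}

Set $V(a,b):=(|a|+|b|)^{p-2}|a-b|^2$, with $V(0,0):=0$, and $P(a,b):=|a-b|^p-|b|^p$. We recall that
\begin{equation}\label{eq:mono}
(\Psi_p(a)-\Psi_p(b))(a-b)\approx V(a,b),\qquad \big||a|^p-|b|^p\big|\le p\,(|a|+|b|)^{p/2}V(a,b)^{1/2}.
\end{equation}

\begin{lemma}[Algebraic inequalities]\label{lem:alg}
\begin{itemize}
\item[(a)] If $0\le\lambda\le\lambda_0$ and $\epsilon>0$, then $\lambda|a|^{p-1}|b-a|\le\epsilon V(a,b)+C(p,\epsilon,\lambda_0)\lambda^2|a|^p$.
\item[(b)] $|P(a,b)|\le C|a|(|a|+|b|)^{p-1}$. If $a,\tilde a\in[0,T]$ and $b,\tilde b\ge0$, then
\[
|P(\tilde a,\tilde b)-P(a,b)|\le C(T+b)^{p-1}|\tilde a-a|+CT(T+b+\tilde b)^{p-2}|\tilde b-b| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may take $|a|=1$. With $t:=|b-a|$ we have $V\ge c(1+t)^{p-2}t^2$. If $t\le\Lambda\lambda$, the left side is at most $\Lambda\lambda^2$. Otherwise, since $(1+t)^{p-2}t$ is increasing,
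\[
(1+t)^{p-2}t\ge\lambda\Lambda\min\{1,(1+\Lambda\lambda_0)^{p-2}\}\ge\lambda/(c\epsilon),
\]
provided $\Lambda$ is large.

(b) We have $|\partial_aP|\le p(|a|+|b|)^{p-1}$ and $P(0,b)=0$. For $a\in[0,T]$ and $b\ge0$, \eqref{eq:mono} gives $|\partial_bP|\le Ca(a+b)^{p-2}\le CT(T+b)^{p-2}$. Integrate first in $a$ and then in $b$.
\end{proof}

The next lemma is needed only in Section~\ref{sec:lim}. For $p\ge2$ and nonnegative solutions it is contained in \cite{Nys}. The barrier below follows the constructions of \cite{IMS16,IMS20}.

\begin{lemma}[Solutions in a half-space]\label{lem:liou}
Let $U\in W^{s,p}_{\rm loc}(\R^N)$ solve $\pl U=0$ in $\HH$, and let $|U|\le Cw_0$ in $\R^N$. Then $U$ is a multiple of $w_0$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $U$. Suppose that $m:=\inf_\HH U/w_0$ is smaller than $m':=\sup_\HH U/w_0$, and set $U_\rho:=\rho^{-s}U(\rho\,\cdot)$. Replacing $U$ by $-U$ if necessary, we have $U_\rho(4e_N)\ge\frac{m+m'}2w_0(4e_N)$ along a sequence $\rho\to\infty$. By (K2) there is a fixed nonzero $\psi\ge0$ in $C_c^\infty(B_1(4e_N))$ with $U_\rho\ge mw_0+\psi$ along this sequence. It suffices to show that $U_\rho\ge(m+\epsilon)w_0$ in $B_{1/2}$ for a fixed $\epsilon>0$, since letting $\rho\to\infty$ then contradicts the definition of $m$.

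If $m=0$, this follows from (K3) and (K4) in unit balls tangent to $\partial\HH$. If $m\ne0$, take $\zeta\in C_c^\infty(B_1)$ equal to $1$ in $B_{1/2}$, and set
\[
W:=(m+\epsilon\zeta)w_0=m\,w_0\circ\Phi^{-1},\qquad\Phi^{-1}(x):=\big(x',(1+\epsilon\zeta(x)/m)^{1/s}x_N\big).
\]
Since $\|\Phi-\mathrm{id}\|_{C^2}\le C\epsilon$, the kernel $K_\Phi$ differs from $J_\Phi(x)^2|D\Phi(x)(x-y)|^{-N-sp}$ by at most $C\epsilon\min\{|x-y|,1\}K$. The latter kernel is even and homogeneous in $y-x$. By \eqref{eq:line}, applied on each line through $x$, its principal value against $\Psi_p(\delta w_0)$ vanishes, locally uniformly in $\HH$. Changing variables in the weak formulation and using $|\delta w_0|\le|x-y|^s$, we obtain
\[
|\pl W|\le C\epsilon\int_{\R^N}\min\{|y|,1\}\,|y|^{-N-s}\,dy\le C\epsilon\qquad\text{weakly in }\HH .
\]
Adding $\psi$ to $W$ changes the operator at $x\in B_1^+$ by $\int\big(\Psi_p(\delta W-\psi(y))-\Psi_p(\delta W)\big)K\,dy\le-c$, with $c>0$ independent of $\epsilon$. For small $\epsilon$, the function $W+\psi$ is therefore a subsolution in $B_1^+$. It lies below $U_\rho$ outside $B_1^+$, and (K1) concludes the proof.
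\end{proof}

\section{The boundary measure and its size}\label{sec:mu}

\subsection{Domain variations}

Let $u$ solve \eqref{mp} with $\Omega=\Omega_\varphi$ and $f$ bounded. For $X\in C_c^\infty(B;\R^N)$ and small $\epsilon$, put $\Phi_\epsilon:=\mathrm{id}+\epsilon X$ and $u_\epsilon:=u\circ\Phi_\epsilon^{-1}$. Then $K_{\Phi_\epsilon}=\big(1+\epsilon D_X+O(\epsilon^2\|\nabla X\|_\infty^2)\big)K$, where
\[
D_X(x,y):=\dv X(x)+\dv X(y)-(N+sp)\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^2}.
\]
Let $O$ be open with $\supp X\subset O\Subset B$. A change of variables gives
\[
\iint(|\delta u_\epsilon|^p-|\delta u|^p)K=\iint_{O\times O}|\delta u|^p(K_{\Phi_\epsilon}-K)+2\iint_{O\times O^c}P(u(x),u(y))(K_{\Phi_\epsilon}-K).
\]
In the last integral only $x\in\supp X$ contributes, so it converges by Lemma~\ref{lem:alg}(b). Dividing by $2p$ and differentiating at $\epsilon=0$, we obtain the linear functional
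\begin{equation}\label{eq:S}
\cS_u(X):=\frac1{2p}\iint_{O\times O}|\delta u|^pD_XK+\frac1p\iint_{O\times O^c}P(u(x),u(y))D_XK ,
\end{equation}
which therefore does not depend on $O$.

Suppose now that $f$ is constant. If $u_\epsilon=0$ in $B\setminus\Omega_\varphi$, we may test the equation with $u_\epsilon-u$. This yields
\begin{equation}\label{eq:breg}
\epsilon\Big(\cS_u(X)-f\!\int u\dv X\Big)+O(\epsilon^2)=\frac1{2p}\iint\Big(|\delta u_\epsilon|^p-|\delta u|^p-p\Psi_p(\delta u)\,\delta(u_\epsilon-u)\Big)K ,
\end{equation}
and the integrand on the right is nonnegative by convexity. This applies to $X=\phi e_N$ with $\phi\ge0$ and $\epsilon>0$. It applies with both signs of $\epsilon$ if $\supp\phi$ misses the graph. Hence there is a nonnegative Radon measure $\mu=\mu_u$ on $\{y':\bar y\in B\}$ such that
\begin{equation}\label{eq:mu}
\int\phi(\bar y)\,d\mu(y')=\cS_u(\phi e_N)-f\int u\,\partial_N\phi\qquad\text{for all }\phi\in C_c^\infty(B).
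\end{equation}
No sign condition on $u$ has been used.

\subsection{Two-sided bounds}

\begin{proposition}\label{prop:size}
There is $R_0=R_0(N,L)$ such that, if $u\in\cP(\varphi,B)$ and $B_{R_0r}(\bar x)\subset B$, then
\[
\mu(\Delta_r(x'))\approx r^{N-1}\kappa(x',r)^p\approx r^{N-1-sp}\,T(u;\bar x,r)^p .
\]
\end{proposition}

\begin{proof}
The second relation is Lemma~\ref{lem:basic}. For the first, normalize $r=1$, $\bar x=0$ and $T(u;0,1)=1$. The upper bound follows from \eqref{eq:S}, \eqref{eq:mu} and Lemma~\ref{lem:basic}, with a fixed cut-off $\phi$ equal to $1$ on the graph over $\Delta_1$.

For the lower bound, let $\eta>0$ be small. There are a ball $\Delta_{8\rho}(y')\subset\Delta_1$ with $\rho\ge\rho_0(\eta,N,L)>0$ and an affine function $l$ with $|\nabla l|\le\sqrt NL$ such that $|\varphi-l|\le\eta\rho$ in that ball. Indeed, by Rademacher's theorem each $\varphi$ has such a ball with $\eta/2$ in place of $\eta$. The same ball works for all uniformly close functions, and the class of normalized $\varphi$ is compact.

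By \eqref{eq:T}, $T(u;\bar y,\rho)\ge c(\eta)$. After rescaling again, it is thus enough to show, for one fixed $\eta$, that $\mu(\Delta_1)\ge c$ when $T(u;0,1)=1$ and $|\varphi-l|\le\eta$ in $\Delta_8$.

Apply (K3) and (K4) in unit balls tangent from above to the plane $\{x_N=l(x')+\eta\}$. This gives $u\ge c\eta^s$ on
\[
S:=B_{1/4}\cap\{2\eta<x_N-l(x')<4\eta\},\qquad\text{where }|S|\ge c\eta .
\]
Take $X=\phi e_N$ with $1_{B_{1/2}}\le\phi\le1_{B_1}$, and $\epsilon=5\eta$. Then $u_\epsilon=0$ on $S$. For $x\in S$ and $y\in B_1\setminus\Omega_\varphi$ the integrand in \eqref{eq:breg} equals $(p-1)u(x)^pK$, and $\int_{B_1\setminus\Omega_\varphi}K\,dy\ge c\eta^{-sp}$. The error term in \eqref{eq:breg} is uniform by Lemma~\ref{lem:basic}. Therefore
\[
5\eta\,\mu(\Delta_1)+C\eta^2\ge c\eta ,
\]
with $c$ and $C$ independent of $\eta$. Any sufficiently small $\eta$ gives the claim.
\end{proof}

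In particular $\mu$ is locally doubling. If $k$ denotes the density of its absolutely continuous part, then
\begin{equation}\label{eq:dens}
\liminf_{t\to0}\kappa(x',t)^p\approx k(x')\qquad\text{for almost every }x' .
\end{equation}
The task is to show that $\mu$ has no singular part and that $k$ satisfies \eqref{eq:Ainf}.

Fix an even function $\chi\ge0$ in $C_c^\infty(\Delta_1)$ with $\int\chi=1$ and $\chi(0)>0$. Fix also $\chi^0\in C_c^\infty(\R)$ equal to $1$ on $[-C_0,C_0]$, where $C_0=C_0(N,L)$ is large. We set
\begin{equation}\label{eq:X}
\mu_r:=\chi_r*\mu,\qquad X_{x',r}(y):=\chi_r(y'-x')\,\chi^0\Big(\frac{y_N-\varphi(x')}r\Big)e_N .
\end{equation}
By \eqref{eq:mu}, $\mu_r(x')=\cS_u(X_{x',r})-f\int u\dv X_{x',r}$.

\section{An entropy bound for graphs of nearly constant slope}\label{sec:small}

Fix a large $R=R(N,L)$. We call $(\varphi,u)$ a \emph{normalized pair} if $\varphi(0)=0$, $u\in\cP(\varphi,B_R)$ and $T(u;0,1)=1$. In this section we prove the following result.

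\begin{proposition}\label{prop:ent}
There is $\varepsilon=\varepsilon(N,s,p,L)>0$ with the following property. If $(\varphi,u)$ is a normalized pair and $|\nabla\varphi-a_0|\le\varepsilon$ for a constant vector $a_0$, then $\mu=k\,dx'$ in $\Delta_1$ and $\int_{\Delta_1}k\log(1+k)\le C$.
\end{proposition}

Until the last step, $\varepsilon$ is any sufficiently small number, and the constants do not depend on it.

\subsection{Sliding maps and their distortion}

Let $h:=\nabla\varphi-a_0$ and
\[
F(x):=\big(x',\,x_N+\chi_{|x_N|}*\varphi(x')\big),\qquad F(x',0):=\bar x .
\]
Since $\chi$ is even, $\nabla(\chi_t*\varphi)=a_0+\chi_t*h$ and $\partial_t(\chi_t*\varphi)=-\sum_i(y_i\chi)_t*h_i$. For small $\varepsilon$, the map $F$ is therefore uniformly bi-Lipschitz and sends $\HH$ onto $\Omega_\varphi$. Also $|\nabla DF(x)|\le C\varepsilon/|x_N|$.

Put $v:=u\circ F$, $T(x,r):=T(v;x,r)$ and $\kappa(x):=\kappa(x',x_N)$. Since $R$ is large, Lemma~\ref{lem:basic} gives, for $x\in\overline{B_{50}^+}$ and $0<r\le50$,
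\begin{equation}\label{eq:v}
\begin{gathered}
\sup_{B_r(x)}v\le CT(x,r),\qquad[v]^p_{B_r(x)}\le Cr^{N-sp}T(x,r)^p,\qquad r^{sp}f\le CT(x,r)^{p-1},\\
v(x)\approx T(x,x_N)\approx x_N^s\kappa(x)\quad\text{if }x_N>0 .
\end{gathered}
\end{equation}
By Proposition~\ref{prop:size} and Fubini's theorem,
\begin{equation}\label{eq:slice}
\fint_{\Delta_r(x')}\kappa(y',t)^p\,dy'\le C\kappa(x',r)^p\qquad\text{for }|x'|\le7,\ 0<t\le r\le7 .
\end{equation}

Fix $\zeta\in C_c^\infty(B_5)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_4$. We identify $z\in\R^{N-1}$ with $(z,0)$. For $|z|\le r_0$, where $r_0=r_0(N,L)$ is small, define
\[
F_z(x):=F(x+\zeta(x)z),\qquad v_z:=u\circ F_z,\qquad m_z:=M|DF_z-DF| .
\]
The map $F_z$ is also uniformly bi-Lipschitz and sends $\HH$ onto $\Omega_\varphi$. It agrees with $F$ outside $B_5$. By (K5), applied to $F_z-F$, we have almost everywhere
\begin{equation}\label{eq:ker}
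|J_{F_z}-J_F|\le Cm_z,\qquad|K_{F_z}-K_F|\le C\big(m_z(x)+m_z(y)\big)K .
\end{equation}
To control $m_z$, let
\[
g_z(x):=\sup_{|y-x|<|x_N|/2}|DF(y+\zeta(x)z)-DF(y)|,\qquad a_z:=g_z+Mg_z+MMg_z,\qquad b_z:=a_z+|z| .
\]
The bound on $\nabla DF$ shows that $|DF_z-DF|(y)\le g_z(x)+C|z|$ when $|y-x|<|x_N|/2$. Treating balls of radius smaller and larger than $|x_N|/4$ separately, we get
\begin{equation}\label{eq:mb}
\sup_{B_{|x_N|/4}(x)}m_z+Mm_z(x)\le Cb_z(x)\le C .
\end{equation}

\begin{lemma}[Carleson estimate]\label{lem:carl}
For every ball $D$ of radius $\rho$ centred on $\partial\HH$,
\[
\int_D\int_{|z|<r_0}a_z(x)^2\,\frac{dz}{|z|^N}\,dx\le C\varepsilon^2\rho^{N-1}.
\]
\end{lemma}

\begin{proof}
We have $g_z\le C\varepsilon\min\{1,|z|/|x_N|\}$. The range $|z|\ge\rho$ contributes at most $C\varepsilon^2\rho^N\rho^{-1}$. For $|z|<\rho$ we split $g_z$ into its parts inside and outside $4D$.

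The outer part is at most $C\varepsilon(|z|/|x_N|)^{3/4}$. The mean of $|y_N|^{-3/4}$ over $B_\ell(x)$ is at most $C\max\{\ell,|x_N|\}^{-3/4}$. Hence the maximal function of the outer part obeys the same bound everywhere, and it is at most $C\varepsilon(|z|/\rho)^{3/4}$ in $2D$. The iterated maximal function then obeys this last bound in $D$. The resulting contribution is at most
\[
C\varepsilon^2\rho^N\int_{|z|<\rho}(|z|/\rho)^{3/2}|z|^{-N}dz\le C\varepsilon^2\rho^{N-1}.
\]

For the inner part, since $M$ is bounded in $L^2$, it suffices to estimate $\int_{4D}\int_{|z|<\rho}g_z^2|z|^{-N}dz\,dx$. For fixed $x$, the substitution $\tilde z=\zeta(x)z$ produces the factor $\zeta(x)\le1$. We may therefore replace $\zeta$ by $1$.

Up to signs and additive constants, the entries of $|x_N|^j\nabla^jDF$, $0\le j\le N$, are sums of terms $\theta_{|x_N|}*h_i$, with $\theta$ in a finite subset of $C_c^\infty(\Delta_1)$. Apply the Sobolev embedding in $B_{|x_N|/2}(x)$ and Fubini's theorem. Only the restriction $\tilde h$ of $h$ to a ball of radius $13\rho$ is involved. By Plancherel's theorem, the integral is at most
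\begin{multline*}
C\sum_\theta\int_0^\infty\!\!\int_{\R^{N-1}}\|\theta_t*\tilde h(\cdot+z)-\theta_t*\tilde h\|_2^2\,\frac{dz}{|z|^N}\,dt\\
=C\sum_\theta\int|\widehat{\tilde h}(\omega)|^2\int_0^\infty|\omega|\,|\hat\theta(t\omega)|^2dt\,d\omega\le C\|\tilde h\|_2^2\le C\varepsilon^2\rho^{N-1}.
\end{multline*}
This proves the lemma.
\end{proof}

We call a pair $(x,y)$ \emph{close} if $|x-y|<\frac1{16}\max\{|x_N|,|y_N|\}$, and \emph{distant} otherwise. We write $\bar m_z:=m_z(x)+m_z(y)$.

\begin{lemma}\label{lem:pairs}
\begin{itemize}
\item[(a)] Let $D\subset B_5$ be a ball centred on $\partial\HH$, and let $\mathcal G$ be the set of close pairs with at least one point in $D$. Then
\[
\iint_{\mathcal G}|\delta v|^p\,\bar m_z^{\,j}K\le C\int_{(\frac43D)^+}\kappa^pb_z^j,\qquad j=1,2 .
\]
\item[(b)] For $x\in B_5^+$,
\[
f\,m_z(x)+\int_{|y-x|\ge x_N/16}(v(x)+v(y))^{p-1}\,\bar m_zK\,dy\le Cv(x)^{p-1}x_N^{-sp}\,b_z(x).
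\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Close pairs below $\partial\HH$ contribute nothing. By symmetry we may assume $|x-y|<x_N/16$. For every $\tilde x\in B_{x_N/16}(x)$, both points lie in $B_{\tilde x_N/4}(\tilde x)$. Thus $\tilde x\in\frac43D$, and $\bar m_z\le Cb_z(\tilde x)$ by \eqref{eq:mb}. Average over $\tilde x$, and use the bound $\tilde x_N^{-N}[v]^p_{B_{\tilde x_N/4}(\tilde x)}\le C\kappa(\tilde x)^p$ from \eqref{eq:v}.

(b) The term with $f$ is covered by \eqref{eq:v}. Let $\ell$ run through the numbers $2^ix_N/16\le20$, $i\ge0$. By \eqref{eq:v} and \eqref{eq:mb}, the annulus $\ell\le|y-x|<2\ell$ contributes at most $C\ell^{-sp}T(x,\ell)^{p-1}b_z(x)$. The balls $B_{\ell/4}(x+\ell e_N)$ are disjoint, and $v\ge cT(x,\ell)$ on each of them. Hence
\[
\sum_\ell\ell^{-sp}T(x,\ell)^{p-1}\le Cx_N^{-sp}T(x,x_N)^{p-1}\le Cx_N^{-sp}v(x)^{p-1}.
\]
If $|y-x|\ge20$, then $m_z(y)\le C\int_{B_5}|DF_z-DF|\le Cm_z(x)$. This region therefore contributes at most $Cx_N^{-sp}T(x,x_N)^{p-1}m_z(x)$.
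\end{proof}

\subsection{Stability of the solution and of the boundary measure}

Define
\[
\cE_z(x):=\int_{\R^N}V(\delta v,\delta v_z)K\,dy,\qquad I_z:=\int_{B_7^+}\kappa^pb_z^2\,dx .
\]
Keeping only the points $y\in B_{20}\setminus\HH$, where $v=v_z=0$, we find
\begin{equation}\label{eq:hardy}
V(v(x),v_z(x))\le Cx_N^{sp}\,\cE_z(x)\qquad\text{for }x\in B_5^+ .
\end{equation}

\begin{lemma}\label{lem:energy}
We have $\int_{\R^N}\cE_z\le CI_z$.
\end{lemma}

\begin{proof}
The function $w:=v_z-v$ belongs to $W^{s,p}(\R^N)$ and vanishes outside $B_5^+$. In particular $\int\cE_z<\infty$. Test the equation with $w\circ F_z^{-1}$ and with $w\circ F^{-1}$, change variables, and subtract:
\[
\iint\big(\Psi_p(\delta v_z)-\Psi_p(\delta v)\big)\delta w\,K_{F_z}=\iint\Psi_p(\delta v)\,\delta w\,(K_F-K_{F_z})+2f\int(J_{F_z}-J_F)w .
\]
By \eqref{eq:mono} and \eqref{eq:ker},
\[
\int\cE_z\le C\iint|\delta v|^{p-1}|\delta w|\,\bar m_zK+Cf\int m_z|w| .
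\]
On close pairs we use Lemma~\ref{lem:alg}(a) with $\lambda=\bar m_z$, and then Lemma~\ref{lem:pairs}(a). These pairs contribute at most $\frac14\int\cE_z+CI_z$.

On distant pairs we use $|\delta w|\le|w(x)|+|w(y)|$, symmetry and Lemma~\ref{lem:pairs}(b). Together with the term containing $f$, they contribute at most $C\int_{B_5^+}b_zv^{p-1}|w|\,x_N^{-sp}$. By Lemma~\ref{lem:alg}(a) with $\lambda=b_z$ and by \eqref{eq:hardy}, this is also at most $\frac14\int\cE_z+CI_z$.
\end{proof}

\begin{lemma}[Oscillation of $\mu_r$]\label{lem:osc}
If $|z|\le r\le r_0$, then
\[
\int_{\Delta_2}\frac{|\mu_r(x'+z)-\mu_r(x')|^2}{\kappa(x',r)^p}\,dx'\le\frac Cr\,I_z .
\]
\end{lemma}

\begin{proof}
Fix $x_0=(x_0',0)$ with $x_0'\in\Delta_2$. Write $X:=X_{x_0',r}$, $T:=T(x_0,r)$ and $\kappa_0:=\kappa(x_0',r)\approx r^{-s}T$. Choose $x_1\in B_{r/4}(x_0+re_N)$ at which $m_z$ is at most its mean over this ball. Set
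\[
Z:=F_z(x_1)-F(x_1),\qquad G:=F_z-Z .
\]
Then $Z'=z$ and $|Z|\le Cr$. Since $C_0$ is large, the field $X(\cdot-Z)$ represents $\mu_r(x_0'+z)$ through \eqref{eq:mu}.

Let $D:=B_{C_1r}(x_0)$, with $C_1=C_1(N,L)\ge2$ so large that $F^{-1}(\supp X)$ and $G^{-1}(\supp X)$ lie in $\frac12D$. We take $r_0$ so small that $2D\subset B_3$. Formula \eqref{eq:S} with $O=F(D)$ gives
\[
\mu_r(x_0')=\frac1{2p}\iint_{D\times D}|\delta v|^p\,\mathcal K_F+\frac1p\iint_{\frac12D\times D^c}P(v(x),v(y))\,\mathcal K_F-f\int_Dv\,j_F,
\]
where $\mathcal K_F:=D_X(Fx,Fy)K_F$ and $j_F:=J_F\,(\dv X)\circ F$. Using $O=F_z(D)$, we obtain the same formula for $\mu_r(x_0'+z)$, with $(v_z,G)$ in place of $(v,F)$. On the domains of integration we claim that
\begin{equation}\label{eq:KK}
\begin{aligned}
|\mathcal K_G|&\le Cr^{-N}K,&\qquad|\mathcal K_G-\mathcal K_F|&\le Cr^{-N}\big(\bar m_z+m_z(x_1)\big)K,\\
|j_G|&\le Cr^{-N},&|j_G-j_F|&\le Cr^{-N}\big(m_z(x)+m_z(x_1)\big).
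\end{aligned}
\end{equation}
Indeed, $|\nabla^iX|\le Cr^{1-N-i}$. Since $G(x_1)=F(x_1)$, (K5) gives $|Gx-Fx|\le Cr(m_z(x)+m_z(x_1))$ in $D$. It also gives $|(Gx-Gy)-(Fx-Fy)|\le C\bar m_z|x-y|$ for all $x,y$. On $D\times D$, write the quotient in $D_X(a,b)$ as
\[
\int_0^1\omega\cdot DX(b+t(a-b))\,\omega\,dt,\qquad\omega:=\frac{a-b}{|a-b|}.
\]
On $\frac12D\times D^c$ this quotient equals $X(a)\cdot(a-b)/|a-b|^2$, where $|a-b|\ge cr$, and $\dv X(b)=0$. Together with \eqref{eq:ker}, these facts prove \eqref{eq:KK}.

We now replace first $F$ by $G$, and then $v$ by $v_z$.

\emph{Change of the map.} By \eqref{eq:v} and Lemma~\ref{lem:alg}(b), the terms containing $m_z(x_1)$ contribute at most $C\kappa_0^pm_z(x_1)$. By the choice of $x_1$, this is at most $Cr^{-N}\int_{D^+}\kappa^pb_z$. For the other terms we use Lemma~\ref{lem:pairs}(a) on close pairs. On distant pairs we use symmetry and Lemma~\ref{lem:pairs}(b), through the bounds
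\[
|\delta v|^p\le(v(x)+v(y))^p,\qquad|P(v(x),v(y))|\le Cv(x)(v(x)+v(y))^{p-1}.
\]
Lemma~\ref{lem:pairs}(b) also covers the term with $f$. By \eqref{eq:slice}, the total change is at most
\[
Cr^{-N}\int_{(2D)^+}\kappa^pb_z\le C\kappa_0^{p/2}\Big(r^{-N}\int_{(2D)^+}\kappa^pb_z^2\Big)^{1/2}.
\]

\emph{Change of the function.} Since $|z|\le r$, \eqref{eq:v} gives $[v]_D^p+[v_z]_D^p\le Cr^N\kappa_0^p$. It also gives $\bar v:=v+v_z\le CT(x_0,\ell)$ in $B_\ell(x_0)$ for $r\le\ell\le20$. By \eqref{eq:mono}, the integral over $D\times D$ changes by at most $C\kappa_0^{p/2}(\fint_D\cE_z)^{1/2}$. By Lemma~\ref{lem:alg}(b), the other two integrals change by at most
\begin{equation}\label{eq:far}
C\sum_\ell\fint_{B_\ell(x_0)}T\ell^{-sp}(T+\bar v)^{p-2}|w| ,
\end{equation}
where $w=v_z-v$ and $\ell=2^iC_1r$, $i\ge0$. Only $\ell\le20$ is needed, because $w=0$ outside $B_5^+$.

By \eqref{eq:hardy}, $|w|\le C\bar v^{(2-p)/2}y_N^{sp/2}\cE_z^{1/2}$ at $y\in B_5^+$. If $p\le2$, we combine this with $(T+\bar v)^{p-2}\le(T\bar v)^{(p-2)/2}$. If $p>2$, we use the following consequences of \eqref{eq:T} and \eqref{eq:v} in $B_\ell^+(x_0)$:
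\[
T+\bar v\le CT(x_0,\ell),\qquad\bar v\ge c(y_N/\ell)^{\frac{sp}{p-1}}T(x_0,\ell),\qquad T(x_0,\ell)\le(\ell/r)^{\frac{sp}{p-1}}T .
\]
The first two give $(T+\bar v)^{p-2}|w|\le CT(x_0,\ell)^{(p-2)/2}\ell^{sp/2}\cE_z^{1/2}$. In both cases the integrand in \eqref{eq:far} is at most
\[
C\kappa_0^{p/2}(r/\ell)^\alpha\,\cE_z^{1/2},\qquad\alpha:=\frac{sp}{2\max\{1,p-1\}}>0 .
\]

\emph{Conclusion.} Put $\Theta:=\cE_z+\kappa^pb_z^21_{B_7^+}$. The two steps and the Cauchy--Schwarz inequality give
\[
\kappa_0^{-p}\,|\mu_r(x_0'+z)-\mu_r(x_0')|^2\le C\sum_{i\ge0}2^{-i\alpha}\fint_{2^iD}\Theta .
\]
Finally, $\int\big(\fint_{B_\ell(x_0',0)}\Theta\big)dx_0'\le C\ell^{-1}\int\Theta$, and $\int\Theta\le CI_z$ by Lemma~\ref{lem:energy}.
\end{proof}

\subsection{The entropy estimate}

\begin{proof}[Proof of Proposition~\ref{prop:ent}]
Let $\nu_r:=\chi_r*\mu_r$. By Proposition~\ref{prop:size}, $\nu_r\approx\kappa(\cdot,r)^p$ in $\Delta_2$. Since $\partial_r\chi_r=-\dv[(y\chi)_r]$, we have
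\[
\partial_r\nu_r=-\dv W_r,\qquad W_r:=2(y\chi)_r*\mu_r,\qquad r\nabla\nu_r=(\nabla\chi)_r*\mu_r .
\]
Clearly $|W_r|\le2\nu_r$. Both $y\chi$ and $\nabla\chi$ have mean zero, so
\[
|W_r|+r|\nabla\nu_r|\le C\fint_{|z|<r}|\mu_r(\cdot+z)-\mu_r|\,dz .
\]
Let $H(t):=(1+t)\log(1+t)$, and take $\vartheta\ge0$ in $C_c^\infty(\Delta_2)$ equal to $1$ in $\Delta_{3/2}$. We have $\int_{\Delta_2}\nu_r\le C$ and $\nu_r\le Cr^{1-N}$. Lemma~\ref{lem:osc} therefore yields
\[
\Big|\frac d{dr}\int\vartheta H(\nu_r)\Big|\le\int\vartheta\,\frac{|W_r||\nabla\nu_r|}{\nu_r}+\int|\nabla\vartheta||W_r|H'(\nu_r)\le\frac C{r^{N+1}}\int_{|z|<r}I_z\,dz+C\log\frac2r .
\]
Integrating from $\rho$ to $r_0$, we obtain
\begin{equation}\label{eq:ent1}
\int_{\Delta_{3/2}}H(\nu_\rho)\le C+C\int_{B_7^+}\kappa^p\int_{|z|<r_0}\frac{a_z^2+|z|^2}{\max\{|z|,\rho\}^N}\,dz\,dx .
\end{equation}
By \eqref{eq:slice}, the term with $|z|^2$ is bounded. So is the part where $x_N<\rho$, because the inner integral is at most $C/\rho$. For the rest, let
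\[
M_\rho\mu(y'):=\sup_{\rho\le r\le1}r^{1-N}\mu(\Delta_r(y')).
\]
If $x\in B_7^+$, $x_N\ge\rho$ and $|y'-x'|<x_N$, then $\kappa(x)^p\le CM_\rho\mu(y')$ by Proposition~\ref{prop:size}. By Lemma~\ref{lem:carl} and Carleson's embedding, \eqref{eq:ent1} becomes
\begin{equation}\label{eq:ent2}
\int_{\Delta_{3/2}}H(\nu_\rho)\le C+C\varepsilon^2\int_{\Delta_{14}}M_\rho\mu .
\end{equation}

Let $\Lambda(\rho)$ be the supremum of $\int_{\Delta_1}M_\rho\mu$ over all pairs that satisfy the hypotheses with the given $\varepsilon$. It is finite, since $\Lambda(\rho)\le C\rho^{1-N}$. Cover $\Delta_{14}$ by boundedly many balls $\Delta_{1/2}(y')$ with $y'\in\Delta_{14}$. For each of them $B_{R/2}(\bar y)\subset B_R$. Hence $u(\bar y+\cdot/2)/T(u;\bar y,\frac12)$, with the rescaled graph, satisfies the same hypotheses. Since $M_{2\rho}\le M_\rho$, this gives
\[
\int_{\Delta_{14}}M_\rho\mu\le C+C\Lambda(\rho).
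\]
On the other hand, $\mu(\Delta_r(y'))\le\int_{\Delta_{3r}(y')}\nu_\rho$ for $r\ge\rho$. Thus $M_\rho\mu\le C+CM(\nu_\rho1_{\Delta_{3/2}})$ in $\Delta_1$. By (K5) and \eqref{eq:ent2},
\[
\Lambda(\rho)\le C+C\varepsilon^2\Lambda(\rho).
\]
We now fix $\varepsilon$ with $C\varepsilon^2\le\frac12$. Then $\Lambda(\rho)\le C$, and \eqref{eq:ent2} gives $\int_{\Delta_{3/2}}H(\nu_\rho)\le C$ for all $\rho<r_0$. The functions $\nu_\rho$ are therefore uniformly integrable. They converge weakly to $\mu$, and the proposition follows.
\end{proof}

\section{General Lipschitz graphs and the reverse H\"older inequality}\label{sec:gen}

By a \emph{box} we mean a product $\cR\subset[-L,L]^{N-1}$ of closed intervals. We call it \emph{good} if there is $\theta>0$ such that every normalized pair with $\nabla\varphi\in\cR$ satisfies
\[
\big|\{x'\in\Delta_1:\ \liminf_{t\to0}\kappa(x',t)\ge\theta\}\big|\ge\theta .
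\]
A cube in $\R^{N-1}$ with centre $x'$ and diameter $r$ is \emph{admissible} for $(\varphi,B)$ if $B_{2Rr}(\bar x)\subset B$.

\begin{lemma}\label{lem:good}
Let $\cR$ be good, $\nabla\varphi\in\cR$ and $u\in\cP(\varphi,B)$. On every admissible cube $Q_0$ we have $\mu=k\,dx'$, and \eqref{eq:Ainf} holds with constants depending only on $N,s,p,L,\theta$.
\end{lemma}

\begin{proof}
Let $Q\subset Q_0$ be a cube, and rescale its inscribed ball to $\Delta_1$. By Proposition~\ref{prop:size} and \eqref{eq:dens}, we have $k\ge c\mu(Q)/|Q|$ on a subset of $Q$ of measure at least $c|Q|$. If $E\subset Q$ and $|E|\le\frac c2|Q|$, then $\mu(Q\setminus E)\ge\frac{c^2}2\mu(Q)$. Now apply (K6).
\end{proof}

\begin{proposition}\label{prop:good}
The box $[-L,L]^{N-1}$ is good.
\end{proposition}

\begin{proof}
Boxes of diameter at most $\varepsilon$ are good. Indeed, Propositions~\ref{prop:size} and \ref{prop:ent} give $\int_{\Delta_1}k\ge c$ and $\int_{\Delta_1}k\log(1+k)\le C$. Hence $k\ge c'$ on a set of measure at least $c'$, and \eqref{eq:dens} applies.

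Let $\cR$ be a box and consider one of its sides, say the first, $[\gamma,\gamma+4\omega]$. Let $\cR^-$ and $\cR^+$ be obtained by replacing this side with $[\gamma,\gamma+3\omega]$ and $[\gamma+\omega,\gamma+4\omega]$. We show that $\cR$ is good if both $\cR^\pm$ are. The proposition then follows in finitely many steps.

Let $(\varphi,u)$ be a normalized pair with $\nabla\varphi\in\cR$, and fix a closed cube $Q\subset\Delta_1$ with sides parallel to the axes. Assume that $\fint_Q\partial_1\varphi\le\gamma+2\omega$; the other case is symmetric and uses $\cR^+$. Define
\[
\tilde\varphi(x'):=\max_{y'\in Q}\Big\{\varphi(y')+\min_{a\in\cR^-}a\cdot(x'-y')\Big\}.
\]
Then $\nabla\tilde\varphi\in\cR^-$. Since $\nabla\varphi\in\cR$, for $x'\in Q$ the formula reduces to
\[
\tilde\varphi(x')=\max\{\varphi(x'+te_1)-(\gamma+3\omega)t:\ t\ge0,\ x'+te_1\in Q\}.
\]
Thus $\tilde\varphi\ge\varphi$ in $Q$, with equality on the face where $x_1$ is largest. Moreover, $\partial_1\tilde\varphi=\gamma+3\omega$ almost everywhere in $Q\setminus E$, where $E:=Q\cap\{\tilde\varphi=\varphi\}$. Consequently
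\[
\gamma|E|+(\gamma+3\omega)|Q\setminus E|\le\int_Q\partial_1\tilde\varphi\le\int_Q\partial_1\varphi\le(\gamma+2\omega)|Q|,
\]
which gives $|E|\ge|Q|/3$.

By (K3) there is a fixed nonzero $\psi\ge0$ in $C_c^\infty(B_1(\frac R2e_N))$ with $\psi\le u$. Let $\tilde u$ solve $\pl\tilde u=0$ in
\[
D:=\{x:\ x'\in\operatorname{int}Q,\ \tilde\varphi(x')<x_N<R/4\}\subset\Omega_\varphi\cap B_{R/2},
\]
with $\tilde u=\psi$ outside $D$. By (K1), $0\le\tilde u\le u$. Hence
\begin{equation}\label{eq:contact}
\kappa_u(x',t)\ge\kappa_{\tilde u}(x',t)\qquad\text{for }x'\in E,
\end{equation}
where $\kappa_{\tilde u}$ is taken with respect to $\tilde\varphi$. We have $\tilde u\in\cP(\tilde\varphi,\tilde B)$ for every ball $\tilde B$ centred on the graph of $\tilde\varphi$ whose projection lies in $Q$.

Divide $Q$ into equal cubes of a small side $c(N,L)$. Those that are not admissible for any such $\tilde B$ lie near $\partial Q$, and they cover at most $|Q|/6$. So there is an admissible cube $Q'$ with $|E\cap Q'|\ge|Q'|/6$. By Lemma~\ref{lem:good}, $\mu_{\tilde u}=\tilde k\,dx'$ on $Q'$. Since $\tilde u\ge\psi$, Proposition~\ref{prop:size} gives $\fint_{Q'}\tilde k\ge c$. By the second inequality in \eqref{eq:Ainf}, $\tilde k\ge c'$ outside a subset of $Q'$ of measure at most $|Q'|/12$. Together with \eqref{eq:dens} and \eqref{eq:contact}, this shows that $\cR$ is good.
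\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(a)}]
After a rotation, $u\in\cP(\varphi,B)$. By Proposition~\ref{prop:good} and Lemma~\ref{lem:good}, $\mu=k\,dx'$. Cover the projection of $\Sigma$ by boundedly many cubes $Q$ of side $cr$ such that $3Q$ is admissible. Then $\fint_{3Q}k\approx(u(x_r)/r^s)^p$.

Let $\xi\in\Sigma$, $\xi'\in Q$, $x\in\Gamma_r(\xi)$ and $\rho:=|x-\xi|$. By (K2), (K3) and Proposition~\ref{prop:size},
\[
\Big(\frac{u(x)}{d(x)^s}\Big)^p\approx\rho^{-sp}T(u;\xi,\rho)^p\approx\fint_{\Delta_{c\rho}(\xi')}k .
\]
Using Jensen's inequality for the second bound, we get
\[
(\cN_r^+u(\xi))^p\le CM(k1_{3Q})(\xi'),\qquad(\cN_r^-u(\xi))^{-p\beta/2}\le CM(k^{-\beta/2}1_{3Q})(\xi').
\]
The maximal theorem in $L^{1+\beta}$ and in $L^2$, together with \eqref{eq:Ainf}, proves (a) with $q=p(1+\beta)$ and $\tau=p\beta$.
\end{proof}

\section{Nontangential limits and the Hopf lemma}\label{sec:lim}

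\subsection{A convergence criterion}

\begin{lemma}\label{lem:blow}
Let $u$ solve \eqref{mp} with $\Omega=\Omega_\varphi$ and $f$ bounded, and suppose that $|u|\le v$ for some $v\in\cP(\varphi,B)$. Set $S_r(x'):=\cS_u(X_{x',r})$. For almost every $x'$ with $\bar x\in B$ the following holds: if $S_{2^{-j}}(x')$ converges as $j\to\infty$, then $\partial^su(\bar x)$ exists.
\end{lemma}

\begin{proof}
By Section~\ref{sec:gen}, $\mu_v=k\,dx'$. Let $x'$ be a Lebesgue point of $k$ at which $\varphi$ is differentiable, and let $n$ be the inner normal at $\xi:=\bar x$. Constants may now depend on $x'$, $v$ and $\|f\|_\infty$.

Put $u_r(y):=r^{-s}u(\xi+ry)$. By Lemma~\ref{lem:basic} and Proposition~\ref{prop:size}, $|u_r(y)|\le C|y|^s$ for $|y|\le c/r$. The region $|y|>c/r$ contributes $O(r^s)$ to the tail integral of $u_r$, and the right-hand side of its equation is $O(r^s)$. By (K2), every sequence $r\to0$ has a subsequence along which $u_r$ converges to a function $U$. The convergence is locally uniform in $\{y\cdot n\ne0\}$, weak in $W^{s,p}_{\rm loc}(\R^N)$, and holds in $\Ls$.

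For any ball $O$, the functions $\Psi_p(\delta u_r)K^{1-1/p}$ are bounded in $L^{p/(p-1)}(O\times O)$ and converge almost everywhere, hence weakly. So $\pl U=0$ in $\{y\cdot n>0\}$. Proposition~\ref{prop:size} and the Lebesgue point property give $|U|\le C(y\cdot n)_+^s$. By Lemma~\ref{lem:liou}, $U=\lambda(y\cdot n)_+^s$ for some $\lambda\in\R$.

Let $0\le\phi\in C_c^\infty(O)$. Test the two equations with $\phi u_r$ and $\phi U$, and write $\delta(\phi u_r)=\phi(x)\delta u_r+u_r(y)\delta\phi$ on $O\times O$. The term containing $\delta\phi$ converges by the weak convergence above. The integrals over the complement of $O\times O$ converge as well. It follows that
\[
\iint_{O\times O}\phi(x)|\delta u_r|^pK\longrightarrow\iint_{O\times O}\phi(x)|\delta U|^pK .
\]
By Scheff\'e's lemma, $|\delta u_r|^pK\to|\delta U|^pK$ in $L^1_{\rm loc}(\R^{2N})$. With $X^0(y):=\chi(y')\chi^0(y_N)e_N$, scaling now gives
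\[
S_r(x')=\cS_{u_r}(X^0)\longrightarrow\cS_U(X^0)=\gamma_0|\lambda|^p .
\]
Here $\gamma_0$ is the value of $\cS(X^0)$ for the function $(y\cdot n)_+^s$. It is positive by Proposition~\ref{prop:size}.

Since $U$ is homogeneous, replacing the radii by comparable dyadic ones does not change $\lambda$. The hypothesis therefore determines $|\lambda|$. The possible values of $\lambda$ form the cluster set of the continuous function $r\mapsto u_r(n)$, which is an interval. Hence $\lambda$ is unique, and $u_r\to\lambda(y\cdot n)^s_+$ as $r\to0$. As $d(\xi+ry)/r\to y\cdot n$ locally uniformly in $\{y\cdot n>0\}$, we conclude that $\partial^su(\xi)=\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(b)}]
By \eqref{eq:mu}, $S_r(x')=\mu_r(x')+f\int u\dv X_{x',r}$. At a Lebesgue point of $k$, the first term tends to $k(x')$ and the second is $O(r^s)$. Lemma~\ref{lem:blow} with $v=u$ shows that $\partial^su$ exists almost everywhere. Since $\cN_r^-u\le\partial^su\le\cN_r^+u$, the other assertions follow from part (a) and Jensen's inequality.
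\end{proof}

\subsection{Bounded right-hand sides}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
We may assume $\|f\|_\infty=1$. Constants may now depend on $\Omega$. Let $v$ be the solution with right-hand side $1$. By (K1), $|u|\le v\le C$.

(a) The $L^q$ bound is Theorem~\ref{mt}(a) for $v$. In a chart, at height $t$ above a boundary point $\xi$, we have $|u/d^s|^{\bar q}\le C(\cN^+_{r_\Omega}u(\xi))^q\,t^{-s(\bar q-q)}$. This is integrable whenever $q\le\bar q<q+1/s$.

(b) For small $\rho\ge0$, let $u^\rho$ be the solution with right-hand side $f1_{\{d>\rho\}}$. Then $u^0=u$ and $|u^\rho|\le v$. Let $0\le\rho'\le\rho$. Testing with $u^\rho-u^{\rho'}$ and using (a) for $v$, we find
\[
\iint V(\delta u^\rho,\delta u^{\rho'})K\le C\int_{\{d\le\rho\}}v\le C\rho^{1+s}.
\]

Cover $L_\rho:=\{x\in\R^N:d(x)<\rho\}$ by balls $B_{2\rho}(\xi_i)$ with $\xi_i\in\partial\Omega$ and with bounded overlap. We apply (K2) to $u^{\rho'}$ at the dyadic scales $\ell\ge\rho$ below a small fixed radius. This gives
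\begin{align*}
\int_{B_{2\rho}(\xi_i)}\int_{\R^N}|\delta u^{\rho'}|^pK&\le C\rho^N\Big(1+\sum_\ell\ell^{-sp}T(v;\xi_i,\ell)^p\Big)\\
&\le C\rho\log\frac1\rho\int_{\partial\Omega\cap B_\rho(\xi_i)}\big(1+(\cN^+_{r_\Omega}v)^p\big)\,d\sigma .
\end{align*}
The sum over $i$ is at most $C\rho\log\frac1\rho$. By \eqref{eq:mono}, the function
\[
\Theta(x):=1_{L_\rho}(x)\int_{\R^N}\big||\delta u^\rho|^p-|\delta u^{\rho'}|^p\big|K\,dy
\]
satisfies $\|\Theta\|_1\le C\rho^{1+s/3}$. For functions in $W^{s,p}(\R^N)$, \eqref{eq:S} reads $\cS_u(Y)=\frac1{2p}\iint|\delta u|^pD_YK$. Hence
\begin{equation}\label{eq:stab}
|\cS_{u^\rho}(Y)-\cS_{u^{\rho'}}(Y)|\le C\|\nabla Y\|_\infty\int_{\supp Y}\Theta\qquad\text{if }\supp Y\subset L_\rho .
\end{equation}

We now work in a chart, and all $L^1$ norms are taken over a fixed compact part of its base. For $\rho>0$ we have $\pl u^\rho=0$ in $\Omega\cap L_\rho$. By a partition of unity, \eqref{eq:mu} defines a measure $\mu^\rho\ge0$ and holds for test functions supported in $L_\rho$.

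Fix a power of two $C_2$ such that $\supp X_{x',r}\subset L_{C_2r}$. Let $\eta_\rho$ be a cut-off that equals $1$ near the graph, is supported in its $\rho$-neighbourhood, and satisfies $|\nabla\eta_\rho|\le C/\rho$. Apply \eqref{eq:stab} to $X_{x',r}$ and to $\chi_r(y'-x')\eta_\rho(y)e_N$, and integrate in $x'$. We obtain
\[
\|S_r-\chi_r*\mu^{C_2r}\|_{L^1}\le Cr^{s/3},\qquad\|\chi_r*(\mu^\rho-\mu^{\rho/2})\|_{L^1}\le C\rho^{s/3}\quad\text{for }\rho\le C_2r .
\]
The second bound, with $r$ fixed, shows that the measures $\mu^{2^{-i}}$ have locally bounded mass. Let $\mu^*$ be the weak limit of a subsequence. Summing the bounds gives $\|S_r-\chi_r*\mu^*\|_{L^1}\le Cr^{s/3}$ for $r=2^{-j}$.

This is summable in $j$, and $\chi_r*\mu^*$ converges almost everywhere. Therefore $S_{2^{-j}}$ converges almost everywhere, and Lemma~\ref{lem:blow} applies.
\end{proof}

\subsection{Hopf's lemma at almost every conical point}

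\begin{proof}[Proof of Theorem~\ref{thm:hopf}]
Consider circular cones whose axes lie in a countable dense set of directions. In suitable coordinates each has the form $\mathcal C_L:=\{x_N>L|x'|\}$, and we take $L\in\mathbb N$. The set $\mathcal C'\setminus\{0\}$ is covered by finitely many cones $\mathcal C_{2L}$ with $\mathcal C_L\subset\mathcal C$. It is therefore enough to fix one cone $\mathcal C_L$ and one rational $\rho>0$, and to prove the lower bound in $\mathcal C_{2L}$ at almost every point of
\[
E:=\{\xi\in\partial\Omega:\ \xi+(\mathcal C_L\cap B_\rho)\subset\Omega\}.
\]
After a countable covering and a translation, it suffices to treat $E_0:=E\cap B_\epsilon$, where $0\in E$ and $\epsilon$ is small compared with $\rho/L$. Set
\[
\varphi(x'):=\inf_{\xi\in E_0}\big(\xi_N+L|x'-\xi'|\big),\qquad D:=\{x:\ |x'|<2\epsilon,\ \varphi(x')<x_N<4L\epsilon\}.
\]
No point of $E_0$ lies in the cone of another, so $E_0$ is contained in the graph of $\varphi$. The set $D$ is a bounded Lipschitz domain, and $\overline D+te_N\subset\Omega$ for $0<t<\epsilon$.

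Choose a nonzero smooth $\psi\ge0$, supported near $\frac\rho2e_N$, such that $\psi\le u(\cdot+te_N)$ for all small $t>0$. Let $\tilde u$ solve $\pl\tilde u=0$ in $D$ with $\tilde u=\psi$ outside $D$. By (K1), $\tilde u\le u(\cdot+te_N)$. Letting $t\to0$ gives $\tilde u\le u$ in $D$.

By Theorem~\ref{mt}(b), applied in $D$, we have $\partial^s\tilde u(\xi)>0$ for $\mathcal H^{N-1}$-almost every $\xi\in E_0$. Near $\xi$, the cone $\xi+\mathcal C_{2L}$ is a nontangential approach region for $D$. The lower bound follows.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{BQ} R. Biswas, A. Quaas, Fundamental solutions of the fractional $p$-Laplacian in cone-like domains, with applications to Liouville-type theorems and global H\"older regularity, preprint (2026), arXiv:2611.07157.
\bibitem{BLN} J. P. Borthagaray, W. Li, R. H. Nochetto, Quasi-linear fractional-order operators in Lipschitz domains, \emph{SIAM J. Math. Anal.} \textbf{56} (2024), 4006--4039.
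\bibitem{BP} L. Brasco, E. Parini, The second eigenvalue of the fractional $p$-Laplacian, \emph{Adv. Calc. Var.} \textbf{9} (2016), 323--355.
\bibitem{CF} R. R. Coifman, C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, \emph{Studia Math.} \textbf{51} (1974), 241--250.
\bibitem{CFR} R. Colombo, X. Fern\'andez-Real, X. Ros-Oton, The fractional Laplacian in Lipschitz domains: Dahlberg's Theorem and $L^2$-solvability, preprint (2026), arXiv:2607.14909.
\bibitem{Cozzi} M. Cozzi, Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes, \emph{J. Funct. Anal.} \textbf{272} (2017), 4762--4837.
\bibitem{Dahlberg} B. E. J. Dahlberg, Estimates of harmonic measure, \emph{Arch. Rational Mech. Anal.} \textbf{65} (1977), 275--288.
\bibitem{DKS} B. E. J. Dahlberg, Poisson semigroups and singular integrals, \emph{Proc. Amer. Math. Soc.} \textbf{97} (1986), 41--48.
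\bibitem{David} G. David, Op\'erateurs int\'egraux singuliers sur certaines courbes du plan complexe, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{17} (1984), 157--189.
\bibitem{DJ} G. David, D. Jerison, Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals, \emph{Indiana Univ. Math. J.} \textbf{39} (1990), 831--845.
\bibitem{DPQ} L. M. Del Pezzo, A. Quaas, A Hopf's lemma and a strong minimum principle for the fractional $p$-Laplacian, \emph{J. Differential Equations} \textbf{263} (2017), 765--778.
\bibitem{dkp2} A. Di Castro, T. Kuusi, G. Palatucci, Nonlocal Harnack inequalities, \emph{J. Funct. Anal.} \textbf{267} (2014), 1807--1836.
\bibitem{dkp} A. Di Castro, T. Kuusi, G. Palatucci, Local behavior of fractional $p$-minimizers, \emph{Ann. Inst. H. Poincar\'e C} \textbf{33} (2016), 1279--1299.
\bibitem{DFW} S. M. Djitte, M. M. Fall, T. Weth, A generalized fractional Pohozaev identity and applications, \emph{Adv. Calc. Var.} \textbf{17} (2024), 237--253.
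\bibitem{FKP} R. Fefferman, C. Kenig, J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, \emph{Ann. of Math.} \textbf{134} (1991), 65--124.
\bibitem{Hajlasz} P. Haj\l asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} \textbf{5} (1996), 403--415.
\bibitem{IM} A. Iannizzotto, S. Mosconi, Fine boundary regularity for the singular fractional $p$-Laplacian, \emph{J. Differential Equations} \textbf{412} (2024), 322--379.
\bibitem{IMS16} A. Iannizzotto, S. Mosconi, M. Squassina, Global H\"older regularity for the fractional $p$-Laplacian, \emph{Rev. Mat. Iberoam.} \textbf{32} (2016), 1353--1392.
\bibitem{IMS20} A. Iannizzotto, S. Mosconi, M. Squassina, Fine boundary regularity for the degenerate fractional $p$-Laplacian, \emph{J. Funct. Anal.} \textbf{279} (2020), Article 108659.
\bibitem{JK} D. Jerison, C. Kenig, An identity with applications to harmonic measure, \emph{Bull. Amer. Math. Soc.} \textbf{2} (1980), 447--451.
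\bibitem{KKP} J. Korvenp\"a\"a, T. Kuusi, G. Palatucci, The obstacle problem for nonlinear integro-differential operators, \emph{Calc. Var. Partial Differential Equations} \textbf{55} (2016), Article 63.
\bibitem{LN07} J. L. Lewis, K. Nystr\"om, Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{40} (2007), 765--813.
\bibitem{LN08} J. L. Lewis, K. Nystr\"om, Regularity and free boundary regularity for the $p$ Laplacian in Lipschitz and $C^1$ domains, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{33} (2008), 523--548.
\bibitem{Nys} K. Nystr\"om, Boundary Harnack inequalities for the fractional $p$-Laplacian in Reifenberg flat domains, preprint (2026), arXiv:2610.21689.
\bibitem{Ortega} A. Ortega, Boundary concentration and Pohozaev identity for the fractional $p$-Laplacian, preprint (2026), arXiv:2611.27394.
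\bibitem{RS} X. Ros-Oton, J. Serra, The Pohozaev identity for the fractional Laplacian, \emph{Arch. Ration. Mech. Anal.} \textbf{213} (2014), 587--628.
\bibitem{Savare} G. Savar\'e, Regularity results for elliptic equations in Lipschitz domains, \emph{J. Funct. Anal.} \textbf{152} (1998), 176--201.
\bibitem{Stein} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
\end{thebibliography}
}
\end{document}
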